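\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ee}{\varepsilon}
\newcommand{\db}{\bar\partial}

\title{Pseudo-Anosov simple loops in surface bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a surface bundle with irreducible monodromy over a closed surface of genus at least three has pseudo-Anosov monodromy along some simple closed curve, with finitely many exceptions for each fiber and base. The exceptions with infinite monodromy virtually extend over the Birman exact sequence of the base, and they are holomorphic families of Riemann surfaces over every complex structure on the suitably oriented base.
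\end{abstract}

\maketitle

\section{Introduction}

Much of the geometry of a surface bundle is governed by which of its monodromies are pseudo-Anosov. This principle lies behind Farb and Mosher's theory of convex cocompact subgroups of mapping class groups \cite{FM}. Over a circle, Thurston proved that the bundle is hyperbolic exactly when the monodromy is pseudo-Anosov. The same alternative divides the study of subgroups of fibered $3$--manifold groups between \cite{DKL} and the paper of Leininger and Russell \cite{LR}. Over a surface, each simple closed curve of the base determines an embedded fibered $3$--manifold. We determine when one of these is hyperbolic.

Let $\Sigma$ be a closed oriented surface of genus $h$, and set $\Gamma=\pi_1(\Sigma,z)$ and $\Sigma^z=\Sigma\smallsetminus\{z\}$. Let $S$ be an oriented surface of genus $g$ with $n$ punctures and complexity $\xi(S)=3g-3+n\geq2$. An $S$--bundle over $\Sigma$ is described by its monodromy $\rho\colon\Gamma\to\Mod(S)$. For $\rho(\Gamma)$ to contain a pseudo-Anosov element, it must be \emph{irreducible}, meaning that it preserves no multicurve. Even for infinite $\rho(\Gamma)$, this does not produce a pseudo-Anosov \emph{simple} loop, as the Birman exact sequence
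\[1\longrightarrow\Gamma\longrightarrow\Mod(\Sigma^z)\longrightarrow\Mod(\Sigma)\longrightarrow1\]
shows. Here filling loops are pseudo-Anosov by Kra's theorem \cite{Kra}, but every simple loop is a multitwist. Our first result is that such examples are rare.

\begin{theorem}\label{T:finite}
Suppose $h\geq3$. Up to conjugacy, all but finitely many homomorphisms $\Gamma\to\Mod(S)$ with irreducible image send some nonseparating simple loop to a pseudo-Anosov mapping class.
\end{theorem}

A homomorphism to $\Mod(S)$ is \emph{sufficiently large} if its image contains two independent pseudo-Anosov elements. Every exception to Theorem~\ref{T:finite} either has finite image or is sufficiently large; see \S\ref{S:first}. Our second result says that the Birman sequence is responsible for all exceptions of the latter kind, and that they are algebraic.

\begin{theorem}\label{T:rigid}
Suppose $h\geq3$ and $\rho\colon\Gamma\to\Mod(S)$ is sufficiently large. The following are equivalent.
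\begin{enumerate}
\item No nonseparating simple loop has pseudo-Anosov image.
\item The images of the nonseparating simple loops have bounded stable translation length on the curve graph of $S$.
\item The conjugacy class of $\rho$ has finite $\Mod(\Sigma)$--orbit.
\item There is a finite index subgroup $\Lambda<\Mod(\Sigma^z)$ and a homomorphism $\Lambda\to\Mod(S)$ that agrees with $\rho$ on a finite index subgroup of $\Gamma$.
\item For every complex structure $X$ on $\Sigma$, there is a $\rho$--equivariant holomorphic or antiholomorphic map from $\widetilde X$ to the Teichm\"uller space $\T(S)$.
\item The image of every simple loop has a positive power that is a (possibly trivial) multitwist.
\end{enumerate}
\end{theorem}

Thus a condition on Nielsen--Thurston types alone forces a complex structure on the bundle. We use this to rule out exceptions in many cases.

\begin{corollary}\label{C:main}
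Suppose $h\geq3$ and $M\to\Sigma$ is an $S$--bundle with infinite irreducible monodromy group. Assume one of the following.
\begin{enumerate}
\item $S$ is closed, and $M$ has signature zero or admits no complex structure with either orientation.
\item $S$ has genus at most one, or is closed of genus two.
\item The monodromy of some simple loop has a pseudo-Anosov component.
\end{enumerate}
Then the preimage in $M$ of some nonseparating simple closed curve is a hyperbolic $3$--manifold. If the monodromy is sufficiently large, these $3$--manifolds have unbounded volume.
\end{corollary}

\begin{remark}
The proofs use complete curves in the moduli space of $\Sigma$, and we leave the case $h=2$ open. We do not address Farb and Mosher's question, studied in \cite{LR}, of whether finitely generated purely pseudo-Anosov groups are convex cocompact.
\end{remark}

\subsection{Known results}
Ivanov proved that an infinite irreducible subgroup of $\Mod(S)$ contains a pseudo-Anosov element \cite{Iva}, and Mangahas found one of bounded word length in any generating set \cite{Man}. Neither result gives a simple loop. Bowditch proved a finiteness theorem at the opposite extreme, where every nontrivial loop is pseudo-Anosov \cite{Bow2}.

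The closest earlier work is that of Andr\'e and Le Fils \cite{AL} on homomorphisms from $\Gamma$ to a hyperbolic group. They show that all simple loops have finite order if and only if the $\Mod(\Sigma)$--orbit is finite, and that there are finitely many such homomorphisms up to conjugacy. Their argument combines a version of Serre's lemma with local finiteness of the Cayley graph. Our first step is the same, but the curve graph is not locally finite, and most of our work is needed for that reason. Linear representations with finite orbit are studied in \cite{BGMW,LL}.

Behrstock, Dru\c tu and Sapir showed that a finitely generated group with infinitely many conjugacy classes of homomorphisms to $\Mod(S)$ acts nontrivially on a median space built from subsurface projections \cite{BDS}. Our limiting objects are discrete relatives of theirs.

\subsection{Proof summary}
Consider the family $\E$ of sufficiently large homomorphisms with no pseudo-Anosov nonseparating simple loop. It is invariant under $\Aut(\Gamma)$. We look, for each $\rho\in\E$, for a marking of $S$ that the generators of $\Gamma$ move a uniformly bounded amount in every subsurface. This is done by downward induction on the complexity of the subsurface, starting from Serre's lemma in the curve graph of $S$.

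If the induction fails at some complexity, then the subsurfaces of that complexity with diverging projections become walls for a limiting action of $\Gamma$; see \S\ref{S:second}. By the inductive hypothesis, the generators cross boundedly many walls, and the bound survives every automorphism of $\Gamma$. Serre's lemma no longer applies, because walls coming from disjoint subsurfaces can cross.

We exclude such a system of walls by complex analysis; see \S\ref{S:trivial}. For each complex structure on $\Sigma$, each wall has a harmonic measure. The total energy of these functions is plurisubharmonic on Teichm\"uller space and bounded over complete curves in moduli space. By the maximum principle, we may pass to a limit in which the harmonic measures are pluriharmonic over such a curve. A second application of the maximum principle shows that non-crossing walls define the same holomorphic foliation. The presence of pseudo-Anosov elements then implies that all walls do. This foliation is tangent to the fiber at no more than $2h-2$ points, which is too few to account for the $3h-3$ deformations of $\Sigma$. The same count, with a theorem of Daskalopoulos and Mese \cite{DM}, produces the holomorphic families in \S\ref{S:holomorphic}.

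Plurisubharmonicity of energy, and the role of branch points in its degeneracy, are due to Toledo \cite{Tol}. Markovi\'c used such functions to study finite orbits of mapping class groups \cite{Mar}. The idea that harmonic measures of different ends define a common foliation comes from the theory of K\"ahler groups \cite{Gro,NR,DG}. We cannot quote that theory, since we have an action of $\Gamma$ only, and not of a K\"ahler group extending it.

\section{Preliminaries}

We assume $h\geq3$ throughout. Fix generators $a_1,\dots,a_{2h}$ of $\Gamma$ represented by simple loops, any two of which cross exactly once, at $z$. (Join opposite sides of a $4h$--gon through its center.) Each $a_i$, and each $a_ia_j$ with $i\neq j$, is a nonseparating simple loop. Set $B=\{a_i^{\pm1}\}$, and write $|\gamma|$ for word length.

\subsection{Subsurface projections}
A \emph{domain} is an isotopy class of connected essential subsurface of $S$ other than a pair of pants; we allow $S$ itself. The \emph{level} of a domain $Y$ is $0$ if $Y$ is an annulus and $\xi(Y)$ otherwise. Proper nesting strictly increases level. Two domains \emph{overlap} if they are neither disjoint nor nested. By a \emph{marking} we mean a point of one fixed $\Mod(S)$--orbit of complete markings. We write $d_Y$ for the distance between subsurface projections to the curve graph $\C(Y)$ \cite{MM2}.

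\begin{theorem}\label{T:tools}
There is a constant $E=E(S)$ for which the following hold.
\begin{enumerate}
\item \textup{\cite{MM2}} For each marking $x$ and each $K$, only finitely many $f\in\Mod(S)$ satisfy $d_Y(x,fx)\leq K$ for all $Y$. For any markings $x,y$, the numbers $d_Y(x,y)$ are bounded.
\item \textup{\cite{Beh}} If $Y,Y'$ overlap, then $\min\{d_Y(x,\partial Y'),d_{Y'}(x,\partial Y)\}\leq E$ for every marking $x$.
\item \textup{\cite[Lemma 2.5]{BHS}} For each $K$ there is $P(K)$ such that, if $d_Y(x,y)\geq E$ for $P(K)$ distinct proper domains $Y$, then one of them is properly nested in a domain $W$ with $d_W(x,y)>K$.
\item \textup{\cite{BM}} Any three markings $x_1,x_2,x_3$ have a \emph{centroid}: a marking $m$ with $d_Y(m,x_i)\leq d_Y(x_i,x_j)+E$ for all $Y$ and all $i\neq j$.
\end{enumerate}
\end{theorem}

The graph $\C(S)$ is $\delta$--hyperbolic, and there is $c>0$ such that $d_S(\alpha,f^k\alpha)\geq c|k|$ for every pseudo-Anosov $f$ and curve $\alpha$ \cite{MM1}. All other mapping classes have bounded orbits. The action is acylindrical \cite{Bow1}: for each $\epsilon$, a bounded number of elements move two sufficiently distant points by at most $\epsilon$.

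\begin{lemma}\label{L:short}
There is $r=r(S)$ such that every sufficiently large $\rho\colon\Gamma\to\Mod(S)$ has the following properties.
\begin{enumerate}
\item There are $p,q\in\Gamma$ of length at most $r$ whose images freely generate a purely pseudo-Anosov group.
\item For any proper domains $Y_1,Y_2,Y_3$, there is $\gamma$ with $|\gamma|\leq r$ such that $\rho(\gamma)Y_3$ overlaps $Y_1$ and $Y_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Man}, some element of uniformly bounded length has pseudo-Anosov image $f$. The conjugate $f'$ of $f$ by the image of some generator is independent of $f$. By \cite{Fuj}, there is $k=k(S)$ such that the $k$-th powers of any two independent pseudo-Anosov elements freely generate a purely pseudo-Anosov group. This gives (1). For (2), the estimate above shows that $d_S(f^k\partial Y_3,\partial Y_i)\leq5$ for a uniformly bounded number of integers $k$. For all other $k$, the domains $f^kY_3$ and $Y_i$ overlap.
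\end{proof}

We use Serre's lemma in the following form.

\begin{theorem}[{\cite[Theorem 1.4]{BF}}]\label{T:serre}
Let $f_1,\dots,f_k$ be isometries of a $\delta$--hyperbolic geodesic space. If all $f_i$ and $f_if_j$ have stable translation length at most $L$, then $\inf_x\max_i d(x,f_ix)\leq L+C\delta$, where $C$ is universal.
\end{theorem}

\subsection{Teichm\"uller space and complete curves}\label{S:teich}
Let $\T=\T(\Sigma)$, and let $\B\to\T$ be the Bers fiber space, whose fiber over $X$ is $\widetilde X$. The group $\Mod(\Sigma^z)$, which has index two in $\Aut(\Gamma)$, acts holomorphically on $\B$, and $\B/\Gamma\to\T$ is the universal curve.

\begin{lemma}\label{L:curves}
Let $H_0<\Mod(\Sigma)$ be torsion free of finite index and let $o\in\T/H_0$. There are compact Riemann surfaces $Z_1,\dots,Z_{3h-3}$ and holomorphic maps $(Z_i,o_i)\to(\T/H_0,o)$ whose derivatives at the $o_i$ span the tangent space at $o$.
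\end{lemma}

\begin{proof}
Normalize the Satake compactification of moduli space in $\T/H_0$. The result is projective, and its boundary has codimension at least two because $h\geq3$. Given a tangent line at $o$, intersect $3h-4$ general hypersurfaces of high degree that pass through $o$ and are tangent to this line. We obtain a curve that misses the boundary and is smooth at $o$ with the given tangent. Normalize its component through $o$.
\end{proof}

Let $R$ be an effective divisor on $X\in\T$. An \emph{$R$--lift} of a vector $\zeta\in T_X\T$ is a meromorphic vector field of the universal curve, defined along the fiber $X$, that projects to $\zeta$ and has poles bounded by $R$. Call $R$ \emph{admissible} if there is a conformal pseudometric $e^{\psi}|dw|^2$ on $X$ such that $\psi$ is subharmonic and $\psi-2R(p)\log|w|$ is smooth near $p$, for each point $p$ and coordinate $w$ centered at $p$.

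\begin{lemma}\label{L:count}
If $R$ is admissible, then the vectors that have an $R$--lift do not span $T_X\T$.
\end{lemma}

\begin{proof}
The pseudometric is a smooth Hermitian metric of nonpositive curvature on the line bundle $T_X(R)$. Hence $\deg R\leq2h-2$. Under the Kodaira--Spencer isomorphism $T_X\T\cong H^1(X,T_X)$, a vector is represented by the differences of its local holomorphic lifts. So a vector with an $R$--lift lies in the kernel of $H^1(X,T_X)\to H^1(X,T_X(R))$. This kernel has dimension at most $\deg R<3h-3$.
\end{proof}

\section{Set up}

Fix a nonprincipal ultrafilter $\U$ on $\mathbb N$. All limits and ultraproducts, and the phrase ``almost every,'' refer to $\U$. The following definition records what we need to know about the limits of our homomorphisms. One should regard $\Omega$ as a set of walls, a member of $\A$ as a choice of a side of each wall, and $\ee(\omega,\omega')$ as the side of $\omega$ on which $\omega'$ lies.

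\begin{definition}
A \emph{wall system} with constants $N,r$ consists of
\begin{itemize}
\item a $\Gamma$--set $\Omega$;
\item a nonempty invariant family $\A$ of subsets of $\Omega$, any two of which have finite symmetric difference;
\item an invariant symmetric relation $\pitchfork$ on $\Omega$, and an invariant function $\ee(\omega,\omega')\in\{0,1\}$ on ordered pairs with $\omega\pitchfork\omega'$.
\end{itemize}
We require the following, for every $\phi\in\Aut(\Gamma)$.
\begin{itemize}
\item[(W1)] If $A\in\A$ and $\omega\pitchfork\omega'$, then $1_A(\omega)=\ee(\omega,\omega')$ or $1_A(\omega')=\ee(\omega',\omega)$.
\item[(W2)] Some $A\in\A$ satisfies $|A\sd\phi(b)A|\leq N$ for all $b\in B$.
\item[(W3)] There are $p,q$ of length at most $r$ such that $\phi(p),\phi(q)$ freely generate a group acting freely on $\Omega$.
\item[(W4)] For all $\omega_1,\omega_2,\omega_3$, there is $\gamma$ with $|\gamma|\leq r$ such that $\phi(\gamma)\omega_3\pitchfork\omega_1$ and $\phi(\gamma)\omega_3\pitchfork\omega_2$.
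\end{itemize}
The system is \emph{trivial} if some $\Gamma$--invariant subset of $\Omega$ has finite symmetric difference with the members of $\A$. A \emph{base set} is a set $A$ as in (W2) for $\phi=\mathrm{id}$.
\end{definition}

Precomposing the action with an automorphism of $\Gamma$ gives a \emph{twist} of the system. It has the same constants, and is trivial only if the original is. Since free groups are nonamenable, (W3) gives $C_0=C_0(r)$ with
\begin{equation}\label{E:gap}
\|v\|\leq C_0\max_{b\in B}\|bv-v\|\qquad\text{for all }v\in\ell^2(\Omega).
\end{equation}

Now let $(\Omega_j,\A_j)$ be wall systems with the same constants and with base sets $A_j$. Their \emph{limit} consists of the ultraproduct of the $\Omega_j$, with the induced $\pitchfork$ and $\ee$, and of the ultraproducts of those sequences $A_j'\in\A_j$ for which $\lim|A_j\sd A_j'|<\infty$.

\begin{lemma}\label{L:limit}
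The limit is a wall system with the same constants. If all the $(\Omega_j,\A_j)$ are nontrivial, so is the limit.
\end{lemma}

\begin{proof}
Condition (W1) passes to the limit, and so do (W3) and (W4) because there are finitely many words of length at most $r$. Fix $\phi$, let $A_j'$ be given by (W2), and put $D_j=A_j\sd A_j'$. This is a finite set with $|D_j\sd bD_j|\leq N+N|\phi^{-1}(b)|$ for $b\in B$. By \eqref{E:gap}, $|D_j|$ is bounded, which proves (W2) for the limit. Finally, suppose that changing the ultraproduct of the $A_j$ at finitely many points makes it invariant. Then the corresponding changes make $A_j$ invariant under $B$ for almost every $j$.
\end{proof}

\section{Reduction to the triviality of wall systems}

For $L\geq0$, let $\E_L$ be the set of sufficiently large homomorphisms $\Gamma\to\Mod(S)$ under which every nonseparating simple loop has stable translation length at most $L$ on $\C(S)$. This set is invariant under conjugation and, by the Dehn--Nielsen--Baer theorem, under precomposition with $\Aut(\Gamma)$. In this section we reduce Theorem~\ref{T:finite} first to a bound on subsurface projections for $\E_L$, and then to a statement about wall systems.

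\subsection{First reduction}\label{S:first}
Say that $\E_L$ is \emph{$k$--bounded} if there is $K$ such that each $\rho\in\E_L$ admits a marking $x$ with
\[d_Y(x,\rho(b)x)\leq K\quad\text{for all $b\in B$ and all domains $Y$ of level at least $k$.}\]

\begin{proposition}\label{P:bounded}
For every $L$, the set $\E_L$ is $0$--bounded. Consequently it consists of finitely many conjugacy classes.
\end{proposition}

The second sentence follows from the first by conjugating $x$ to a fixed marking and applying Theorem~\ref{T:tools}(1).

\begin{proof}[Proof of Theorem~\ref{T:finite} assuming Proposition~\ref{P:bounded}]
By \cite{Iva}, an irreducible subgroup of $\Mod(S)$ is finite, is virtually generated by one pseudo-Anosov element, or contains two independent ones. There are finitely many conjugacy classes of finite subgroups, hence of homomorphisms with finite image. In the second case $\rho(\Gamma)$ acts properly and cocompactly on $\mathbb R$ by isometries. By Serre's lemma some $a_i$, or some $a_ia_j$ with $i\neq j$, acts by a nontrivial translation, and its image is pseudo-Anosov. In the third case, the exceptions lie in $\E_0$.
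\end{proof}

\subsection{Second reduction}\label{S:second}
We next deduce Proposition~\ref{P:bounded} from the following, whose proof occupies \S\ref{S:trivial}.

\begin{proposition}\label{P:trivial}
Every wall system is trivial.
\end{proposition}

Theorem~\ref{T:serre} and our choice of generators show that $\E_L$ is $\xi(S)$--bounded. So fix $0\leq k<\xi(S)$, and assume that $\E_L$ is $(k+1)$--bounded with constant $K$. Let $\rho_j$ be any sequence in $\E_L$.

Through the $\rho_j$, the group $\Gamma$ acts on the ultrapowers of the set of markings and of the set of domains. We call their elements \emph{limit markings} and \emph{limit domains}. Level and overlapping are defined for limit domains by what holds almost everywhere. Lemma~\ref{L:short}(1) provides $p,q\in\Gamma$ whose images freely generate a purely pseudo-Anosov group for almost every $j$. The free group $F=\langle p,q\rangle$ acts freely on the proper limit domains.

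For limit markings $x,y$ and a limit domain $Y$, write $x\sim_Yy$ if $\lim d_{Y_j}(x_j,y_j)<\infty$. This is an equivalence relation, whose classes we denote by $[x]_Y$.

\begin{lemma}\label{L:finite}
If $x\sim_Wy$ for all limit domains $W$ of level greater than $l$, then $x\not\sim_Yy$ for only finitely many limit domains $Y$ of level $l$.
\end{lemma}

\begin{proof}
We may assume $l<\xi(S)$. Choose $W_j$ to maximize $d_{W_j}(x_j,y_j)$ among domains of level greater than $l$. By hypothesis these maxima have a finite limit $K'$. By Theorem~\ref{T:tools}(3), there are fewer than $P(K')$ limit domains $Y$ as in the statement.
\end{proof}

Call a limit marking $x$ \emph{central} if $x\sim_W\gamma x$ for all $\gamma\in\Gamma$ and all $W$ of level greater than $k$. It suffices to check this on a generating set. So central markings exist by the inductive hypothesis, and they form a $\Gamma$--invariant set.

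\begin{lemma}\label{L:central}
If $x$ and $y$ are central, then $x\sim_Wy$ for all $W$ of level greater than $k$.
\end{lemma}

\begin{proof}
Otherwise, let $l>k$ be the largest level of a limit domain $W$ with $x\not\sim_Wy$. The set of such $W$ of level $l$ is finite by Lemma~\ref{L:finite}, and is $\Gamma$--invariant by centrality. Since $F$ acts freely on proper limit domains, we must have $W=S$.

Thus $d_S(x_j,y_j)\to\infty$, while each element of $\Gamma$ moves $x_j$ and $y_j$ a bounded distance in $\C(S)$, for almost every $j$. On the middle third of a geodesic from $x_j$ to $y_j$, each element therefore agrees with a translation, up to an error that depends only on $\delta$. So there is $\epsilon=\epsilon(\delta)$ such that any given commutator moves all points of the middle fifth by at most $\epsilon$, for almost every $j$. The commutators $[p^i,q]$, $i\geq1$, have distinct images under $\rho_j$. Taking enough of them contradicts acylindricity.
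\end{proof}

We now construct a wall system. Let $\Omega$ be the set of pairs $(Y,\alpha)$, where $Y$ is a limit domain of level $k$ and $\alpha$ is a $\sim_Y$--class. Set
\[A_x=\{(Y,[x]_Y)\mid Y\text{ has level }k\},\qquad\A=\{A_x\mid x\text{ is central}\}.\]
Declare $(Y,\alpha)\pitchfork(Y',\alpha')$ if $Y$ and $Y'$ overlap. In that case, let $\ee((Y,\alpha),(Y',\alpha'))$ be $1$ exactly when $\lim d_{Y_j}(x_j,\partial Y_j')<\infty$ for $x\in\alpha$.

\begin{lemma}\label{L:system}
These data form a wall system.
\end{lemma}

\begin{proof}
Members of $\A$ have finite symmetric differences by Lemmas~\ref{L:finite} and~\ref{L:central}. Condition (W1) is Theorem~\ref{T:tools}(2). Given $\phi\in\Aut(\Gamma)$, we have $\rho_j\circ\phi\in\E_L$. So there are markings $x_j$ with $d_W(x_j,\rho_j\phi(b)x_j)\leq K$ for all $b\in B$ and all $W$ of level greater than $k$. The limit marking $x$ is central, and $|A_x\sd\phi(b)A_x|\leq2P(K)$ by Theorem~\ref{T:tools}(3). This is (W2). Conditions (W3) and (W4) follow from Lemma~\ref{L:short} applied to $\rho_j\circ\phi$.
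\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bounded} assuming Proposition~\ref{P:trivial}]
Suppose $\E_L$ is $(k+1)$--bounded but not $k$--bounded. Choose $\rho_j\in\E_L$ such that every marking is moved more than $j$, by some generator, in some domain of level at least $k$. The wall system of Lemma~\ref{L:system} is trivial. Hence there are an invariant set $A^*\subset\Omega$, a central marking $x$, and a finite set $\mathcal Y$ of limit domains of level $k$, such that $A^*$ and $A_x$ agree over every $Y\notin\mathcal Y$.

Since $F$ acts freely, there are $\gamma_1,\gamma_2,\gamma_3\in F$ for which the sets $\gamma_i\mathcal Y$ are pairwise disjoint. Let $m$ be the termwise centroid of $\gamma_1x,\gamma_2x,\gamma_3x$. Each $Y$ of level $k$ lies outside $\gamma_i\mathcal Y$ for at least two values of $i$. For both values, $(Y,[\gamma_ix]_Y)$ is the only point of $A^*$ over $Y$, and by Theorem~\ref{T:tools}(4) it equals $(Y,[m]_Y)$. Therefore $A_m=A^*$, and so $m\sim_Ybm$ for all $b\in B$. If $W$ has level greater than $k$, then $\gamma_ix\sim_Wx$ for all $i$, so $m\sim_Wx$. It follows that $m$ is central.

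We have shown that $m\sim_Ybm$ for all $b\in B$ and all limit domains of level at least $k$. This contradicts the choice of $\rho_j$, applied to the markings $m_j$. The proposition follows by downward induction on $k$.
\end{proof}

\section{Wall systems are trivial}\label{S:trivial}

In this section all wall systems have fixed constants $N,r$. A bound is \emph{uniform} if it depends only on these constants and on a compact subset of $\T$ or $\B$ (and on the order of a derivative).

\subsection{Harmonic measures of walls}
Consider a wall system with base set $A$. Let $\Omega_0=\bigcup_{b\in B}(A\sd bA)$, and define
\[|\omega|=\inf\{|\gamma|:\omega\in\gamma\Omega_0\}\in\mathbb N\cup\{\infty\}.\]
The group $\Gamma$ acts on the real affine Hilbert space $1_A+\ell^2(\Omega)$, which does not depend on $A\in\A$. We write $u_\omega$ for the coordinates of a map $u$ to this space.

\begin{lemma}\label{L:harmonic}
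There is a unique smooth equivariant map $u\colon\B\to1_A+\ell^2(\Omega)$ that is harmonic on every fiber. If $|\omega|=\infty$, then $u_\omega=1_A(\omega)$. On compact subsets of $\B$, for some uniform $\eta>0$, there are uniform bounds on
\begin{equation}\label{E:decay}
\sum_{|\omega|<\infty}e^{\eta|\omega|}\,\bigl|D^l\bigl(u_\omega-1_A(\omega)\bigr)\bigr|^2,\qquad l\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth $\chi\colon\B\to[0,1]$, with support proper over $\T$, such that $\sum_\gamma\chi(\gamma^{-1}p)=1$. The map
\[u^0(p)=\sum_\gamma\chi(\gamma^{-1}p)\,1_{\gamma A}\]
is equivariant. On a compact set, $u^0-1_A$ involves only a uniformly bounded number of coordinates, with $|\omega|$ uniformly bounded. We look for $u$ in the form $u^0+v$.

For $X\in\T$ with its hyperbolic metric, equivariant $\ell^2(\Omega)$--valued maps on $\widetilde X$ are $L^2$ functions on the covering space $\widehat X=(\widetilde X\times\Omega)/\Gamma$ of $X$. The spectrum of the nonnegative Laplacian $\Delta$ on $\widehat X$ has a uniform lower bound $\lambda>0$. To see this, let $\bar v\in\ell^2(\Omega)$ be the mean of $v$ over a ball in $\widetilde X$. The Poincar\'e inequality on a larger ball bounds both $\|b\bar v-\bar v\|$, for $b\in B$, and the norm of $v-\bar v$ on a fundamental domain, by a multiple of $\|dv\|$. Now apply \eqref{E:gap}.

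Hence $\Delta v=-\Delta u^0$ has a unique $L^2$ solution. It depends smoothly on $X$, because in a smooth local trivialization of the universal curve, $\Delta$ is a smooth family of isomorphisms between Sobolev spaces. It vanishes on the components of $\widehat X$ where $|\omega|=\infty$, since $u^0$ is constant there.

If $\sigma$ is a bounded Lipschitz function on $\widehat X$ with $|d\sigma|^2\leq\lambda/2$, then
\[\langle\Delta v,e^{2\sigma}v\rangle=\|d(e^\sigma v)\|^2-\bigl\||d\sigma|\,e^\sigma v\bigr\|^2\geq\tfrac\lambda2\|e^\sigma v\|^2,\]
and so $\|e^\sigma v\|\leq\frac2\lambda\|e^\sigma\Delta v\|$. Apply this to truncations of $\sqrt{\lambda/2}$ times the distance to the image of $\{p_0\}\times\Omega_0$, where $p_0\in\widetilde X$ is a base point. This distance is bounded on the support of $\Delta u^0$. At $(p,\omega)$, with $p$ in a compact set, it is comparable to $|\omega|$ up to uniform additive and multiplicative errors. Interior elliptic estimates now give \eqref{E:decay} for derivatives along the fibers. Differentiating the equation in the directions of $\T$ and repeating the argument gives the remaining bounds.
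\end{proof}

Uniqueness has two consequences. First, the twist of the system by $\phi\in\Mod(\Sigma^z)$ has harmonic map $u\circ\phi$. Second, suppose a sequence of systems has harmonic maps $u^j$, and let $\omega=(\omega_j)$ be a wall of the limit. Then $u^j_{\omega_j}$ converges along $\U$, smoothly on compact sets, to the coordinate $u_\omega$ of the harmonic map of the limit. Indeed, the limits of the coordinates exist by \eqref{E:decay}. They are equivariant and fiberwise harmonic, and on each fiber they differ from $u^0$ by an $L^2$ function on $\widehat X$.

\subsection{Two subharmonic functions}
Define $\Gamma$--invariant $(1,1)$--forms on $\B$ by
\[\Theta_0=\sum_\omega i\,\partial u_\omega\wedge\db u_\omega,\qquad
\Theta_1=\sum_\omega\psi_\omega\,i\,\partial u_\omega\wedge\db u_\omega,\qquad\text{where}\quad
\psi_\omega=\sum_{\omega'\pitchfork\omega}\bigl(u_{\omega'}-\ee(\omega',\omega)\bigr)^2.\]
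The sums defining $\Theta_0$ and $\Theta_1$ run over those $\omega$ for which $u_\omega$ is nonconstant. Let $\Phi_0,\Phi_1\colon\T\to\mathbb R$ be the integrals of these forms over the fibers of the universal curve.

\begin{lemma}\label{L:bounded}
These series converge smoothly. The functions $\Phi_0,\Phi_1$ and their derivatives are uniformly bounded on compact sets, and $\Phi_0,\Phi_1$ are bounded on the $\Mod(\Sigma)$--orbit of every compact set.
\end{lemma}

\begin{proof}
Suppose $\omega\in\gamma A\sd\gamma bA$ with $|\gamma|=|\omega|$, and let $\omega'\pitchfork\omega$. The indicator function of one of $\gamma A,\gamma bA$ differs from $\ee(\omega,\omega')$ at $\omega$. By (W1), it equals $\ee(\omega',\omega)$ at $\omega'$. Hence $1_A(\omega')=\ee(\omega',\omega)$ for all but at most $2N(|\omega|+1)$ of the walls $\omega'\pitchfork\omega$. By \eqref{E:decay}, the function $\psi_\omega$ is smooth, and it and its derivatives are $O(|\omega|+1)$. A second use of \eqref{E:decay} gives the convergence and the bounds on compact sets. The last assertion follows by applying these bounds to all twists of the system.
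\end{proof}

Fix $H_0$, $o$ and $Z_1,\dots,Z_{3h-3}$ as in Lemma~\ref{L:curves}, and a lift $X\in\T$ of $o$. Let $\widetilde Z\subset\T$ be the component containing $X$ of the preimage of the union of the images of the $Z_i$. Its stabilizer $H<H_0$ acts cocompactly on it. The set $\widetilde Z$ is covered by lifts $\mathbb D\to\T$ of the universal covers of the $Z_i$, which we call \emph{branches}. Any two of its points are joined by a finite chain of branches. A statement holds \emph{over a branch} if it holds on the pullback of $\B$ to $\mathbb D$. There we use local holomorphic coordinates $(t,w)$, with $t\in\mathbb D$.

\begin{lemma}\label{L:max}
Suppose that $\Phi=\Phi_0$ or $\Phi_1$ is subharmonic on every branch. Then there are $\phi_j\in H$ such that, on every branch, the Laplacian of $\Phi\circ\phi_j$ tends to zero along $\U$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:bounded}, $s=\sup_{\widetilde Z}\Phi$ is finite. Choose $\phi_j\in H$ and points $\tau_j$ in a compact subset of $\widetilde Z$ with $\Phi(\phi_j\tau_j)\to s$. By the same lemma, $\Phi\circ\phi_j$ converges along $\U$, smoothly on compact sets. The limit is subharmonic on branches and attains its maximum over $\widetilde Z$. It is therefore constant on $\widetilde Z$.
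\end{proof}

\begin{lemma}\label{L:pluri}
If there is a nontrivial wall system, then there is one for which every $u_\omega$ is pluriharmonic over every branch.
\end{lemma}

\begin{proof}
A real function $f$ with $f_{w\bar w}=0$ satisfies
\[i\partial\db\,(i\,\partial f\wedge\db f)=-(i\partial\db f)^2=2|f_{w\bar t}|^2\;i\,dw\wedge d\bar w\wedge i\,dt\wedge d\bar t.\]
Integration over the compact fibers commutes with $i\partial\db$. So the Laplacian of $\Phi_0$ on a branch is the fiber integral of a sum of nonnegative terms, one for each $\omega$.

Take $\phi_j$ from Lemma~\ref{L:max}, lift them to $\Mod(\Sigma^z)$, and pass to the limit of the corresponding twists. This is a nontrivial wall system by Lemma~\ref{L:limit}. Each of the nonnegative terms tends to zero, so in the limit $(u_\omega)_{w\bar t}=0$ over every branch, for every $\omega$. Thus $i\partial\db u_\omega=\kappa_\omega\,i\,dt\wedge d\bar t$. This form is closed, so $\kappa_\omega$ depends only on $t$. For each $t$, the vector $(\kappa_\omega(t))_\omega$ lies in $\ell^2(\Omega)$ and is $\Gamma$--invariant. It vanishes by \eqref{E:gap}.
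\end{proof}

\begin{lemma}\label{L:wedge}
If there is a nontrivial wall system, then there is one as in Lemma~\ref{L:pluri} for which, in addition, $\partial u_\omega\wedge\partial u_{\omega'}=0$ over every branch whenever $\omega\pitchfork\omega'$.
\end{lemma}

\begin{proof}
Start with the system from Lemma~\ref{L:pluri}. Over a branch the forms $\partial u_\omega$ are closed, so
\[i\partial\db\,\Theta_1=2\sum_{\omega\pitchfork\omega'}i\,\partial u_{\omega'}\wedge\db u_{\omega'}\wedge i\,\partial u_\omega\wedge\db u_\omega.\]
Each term is nonnegative, and vanishes exactly where $\partial u_\omega\wedge\partial u_{\omega'}$ does. Hence $\Phi_1$ is subharmonic on branches. Apply Lemma~\ref{L:max} and pass to the limit of the twists, as before. Pluriharmonicity persists because $H$ permutes the branches, and each term of the sum vanishes in the limit.
\end{proof}

\subsection{Counting tangencies}

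\begin{proof}[Proof of Proposition~\ref{P:trivial}]
Suppose there is a nontrivial wall system, and choose one as in Lemma~\ref{L:wedge}. Let $\theta_\omega$ be the restriction of $\partial u_\omega$ to the fiber $\widetilde X$. This is a holomorphic $1$--form. Set $\Omega'=\{\omega\mid\theta_\omega\not\equiv0\}$, a $\Gamma$--invariant set. If $\Omega'$ were empty, then $u|_{\widetilde X}$ would be a $\Gamma$--fixed point of $1_A+\ell^2(\Omega)$. The set of coordinates where it exceeds $1/2$ would then be invariant, and would have finite symmetric difference with $A$. So $\Omega'$ is nonempty.

Let $R$ be the pointwise minimum of the divisors of the $\theta_\omega$, for $\omega\in\Omega'$. It descends to $X$. It is admissible, by means of the pseudometric $\sum_\omega|\theta_\omega|^2$, since the logarithm of the norm of a Hilbert space valued holomorphic function is subharmonic.

Consider a branch through $X$. For $\omega\in\Omega'$, the meromorphic vector field
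\[V_\omega=\partial_t-\frac{(u_\omega)_t}{(u_\omega)_w}\,\partial_w\]
along $\widetilde X$ is the unique lift of $\partial_t$ annihilated by $\partial u_\omega$. Its poles are bounded by the divisor of $\theta_\omega$. By Lemma~\ref{L:wedge}, $V_\omega=V_{\omega'}$ whenever $\omega,\omega'\in\Omega'$ and $\omega\pitchfork\omega'$. By (W4), any two elements of $\Omega'$ are related by $\pitchfork$ to a common element of $\Omega'$. So all the $V_\omega$ are equal. Their common value is $\Gamma$--invariant, and descends to an $R$--lift of the tangent vector of the branch.

The tangent vectors of the branches through $X$ span $T_X\T$, and $R$ does not depend on the branch. This contradicts Lemma~\ref{L:count}.
\end{proof}

This completes the proofs of Proposition~\ref{P:bounded} and Theorem~\ref{T:finite}.

\section{Holomorphic families}\label{S:holomorphic}

Give $\T(S)$ the Weil--Petersson metric, which is K\"ahler, geodesically convex and of negative sectional curvature \cite{Wol1,Wol2}. We need the following case of the theorem of Daskalopoulos and Mese.

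\begin{theorem}[{\cite[Corollary 1.3]{DM}}]\label{T:DM}
Let $Q$ be a compact K\"ahler manifold and let $\pi_1Q\to\Mod(S)$ be sufficiently large. There is an equivariant pluriharmonic map $\widetilde Q\to\T(S)$. If its real rank is at least three at some point, then it is holomorphic or antiholomorphic.
\end{theorem}

\begin{proposition}\label{P:holo}
In Theorem~\ref{T:rigid}, condition \textup{(4)} implies condition \textup{(5)}.
\end{proposition}

\begin{proof}
Shrinking $\Lambda$, we may assume that its image $H_0<\Mod(\Sigma)$ is torsion free. Let $\Gamma_1<\Lambda\cap\Gamma$ be a finite index normal subgroup of $\Gamma$ on which the two homomorphisms agree. Given $X\in\T$, take curves $Z_i$ through its image as in Lemma~\ref{L:curves}. Pull back the family of compact curves $\B/\Lambda\to\T/H_0$ to $Z_i$. We obtain a projective surface $Q_i$ and a sufficiently large homomorphism $\pi_1Q_i\to\Lambda\to\Mod(S)$. Let $u_i$ be the map given by Theorem~\ref{T:DM}.

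The restriction of $u_i$ to $\widetilde X$ is harmonic and $\Gamma_1$--equivariant. There is only one such map. Indeed, convexity of energy and negative curvature would otherwise force its image to lie in a geodesic, and a group acting properly on a subinterval of a line is finite or virtually cyclic. So the restriction $u$ is independent of $i$. It is nonconstant, and uniqueness also shows that it is $\Gamma$--equivariant. The form $\partial u=u_w\,dw$ is holomorphic, with values in the pullback of the complexified tangent bundle of $\T(S)$. Let $R$ be its divisor on $X$. By the Bochner formula and nonpositive curvature, $\log|u_w|^2$ is subharmonic. Hence $R$ is admissible.

Suppose that $f=u_i$ has real rank at most two everywhere. Pluriharmonicity gives $\nabla_{\bar w}f_w=\nabla_{\bar t}f_w=0$, so the curvature tensor satisfies $\mathrm{Rm}(f_{\bar w},f_{\bar t})f_w=0$. If $f_w$ and $f_t$ were linearly independent at some point, they would span the complexification of a real $2$--plane. That plane would then have zero sectional curvature, which is impossible. So along $\widetilde X$ the holomorphic sections $f_t$ and $f_w$ are proportional, and $\partial_t-(f_t/f_w)\partial_w$ is a $\Gamma_1$--invariant meromorphic lift of $\partial_t$ with poles bounded by $R$. Averaging over $\Gamma/\Gamma_1$ gives an $R$--lift of the tangent vector of $Z_i$.

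By Lemma~\ref{L:count}, this cannot happen for every $i$. So some $u_i$ has rank at least three at a point, and $u$ is holomorphic or antiholomorphic.
\end{proof}

The sign of the integral over $\Sigma$ of the pulled back K\"ahler form depends only on $\rho$. Hence the same alternative in (5) holds for every $X$.

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
The implications (6)$\Rightarrow$(1)$\Rightarrow$(2) are immediate. If (2) holds, the orbit of $\rho$ lies in some $\E_L$, so Proposition~\ref{P:bounded} gives (3).

Assume (3). Choose a torsion free subgroup $G<\Mod(S)$ of finite index, and consider the group
\[\{(\phi,f)\in\Mod(\Sigma^z)\times G\mid\rho\circ\phi=f\rho f^{-1}\}.\]
Its projection $\Lambda$ to the first factor has finite index. The projection is injective, because the centralizer of two independent pseudo-Anosov elements is finite. The resulting homomorphism $\Lambda\to G$ agrees with $\rho$ on $\rho^{-1}(G)$. This proves (4), and Proposition~\ref{P:holo} gives (5).

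Assume (5). By Royden's theorem \cite{Roy}, the maps $\widetilde X\to\T(S)$ are uniformly Lipschitz from the hyperbolic metric to the Teichm\"uller metric. A simple closed curve can be made arbitrarily short by the choice of $X$, so its image has translation distance zero on $\T(S)$. By Bers's classification \cite{Bers}, this image has no pseudo-Anosov component, which is (6).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Virtually cyclic monodromy was treated in \S\ref{S:first}, so assume that $\rho$ is sufficiently large. If $S$ is closed and Theorem~\ref{T:rigid}(5) holds, then $M$ is diffeomorphic to the total space of a nonisotrivial holomorphic family. Its signature is a nonzero multiple of the Weil--Petersson area of the base \cite{Wol1}, and so is nonzero. Thus (5) fails in the first case of the corollary. It also fails in the second case, since those moduli spaces contain no complete curves. In the third case, (6) fails.

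In all cases (2) fails, so there are nonseparating simple loops whose monodromies have arbitrarily large stable translation length on $\C(S)$. Their mapping tori are hyperbolic by Thurston's theorem. Their volumes are comparable to Weil--Petersson translation distances \cite{Bro}. These are unbounded, since the systole map from $\T(S)$ to $\C(S)$ is coarsely Lipschitz.
\end{proof}

\end{document}
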